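\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jet}{\mathsf{j}}
\newcommand{\eps}{\epsilon}

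\begin{document}

\title[Large deviations for nodal topologies]{Large deviations for the topologies of nodal sets of random band limited functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how unlikely it is for the topologies and nestings of the nodal components of a random band limited function to deviate from their universal laws. On round spheres and on real-analytic surfaces they obey a large deviation principle with a universal rate function, for the full band and for all but countably many proper bands. The same principle holds for every smooth metric once the components of polynomially small depth are discarded. If all components are kept, a deviation has probability $O(T^{-\infty})$ at frequency $T$, and this is optimal for smooth metrics. In dimension at least $8$, analyticity does not restore exponential concentration.
\end{abstract}

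\maketitle

\section{Introduction}

Sarnak and Wigman \cite{SW}, building on work of Nazarov and Sodin \cite{NS,NS2}, proved that the topologies and nestings of the nodal components of a random band limited function have universal limiting distributions. Their proof rests on the ergodic theorem and gives no bound for the probability of a deviation. For exact Laplace eigenfunctions on the sphere, the torus and the plane, exponential upper bounds are known for the number of components \cite{NS,Ro,Pr}, and in the plane also for the nestings \cite{Pr}. In \cite[\S1.6.3]{NS2} the question is left open for other ensembles. The obstacle named there is the small components, which eigenfunctions do not have. For band limited functions, Muirhead and Wigman \cite{MW} recently proved exponential deviation bounds for a local quantity, the volume of an excursion set.

\subsection{Gaussian band-limited functions}

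Let $\M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. Let $\|\cdot\|$ be the $L^2$-norm for its volume measure normalized to have mass one, and let $\{\phi_j\}$ be a real orthonormal basis with $\Delta\phi_j+t_j^2\phi_j=0$. For $0\le\alpha<1$ let $\Ec=\Ec_{\M,\alpha}(T)$ be the span of the $\phi_j$ with $\alpha T\le t_j\le T$. For $\alpha=1$ the condition is $T-\eta\le t_j\le T$, where $\eta=\eta(T)\to\infty$ and $\eta=o(T)$. Put $d=\dim\Ec$, so that $d\asymp T^n$ for $\alpha<1$ and $d\asymp\eta T^{n-1}$ for $\alpha=1$. We study
\[
f=d^{-1/2}\sum_{\phi_j\in\Ec}c_j\phi_j
\]
with independent standard Gaussian coefficients $c_j$.

\subsection{The nodal set and its measures}

Let $\Cc(f)$ be the set of components of $f^{-1}(0)$. They are the edges of the nesting graph $X(f)$, whose vertices are the nodal domains. As in \cite{SW}, a component $c$ has a diffeomorphism type $t(c)$ in the countable set $H(n-1)$ of types of closed hypersurfaces of $\R^n$. It also has an end $e(c)$ in the set $\Tc$ of finite rooted trees, namely the smaller side of $X(f)\setminus c$. If $\M$ is not a sphere these may be undefined for some $c$, and we then give them arbitrary values.

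Let $\mu_{\Cc(f)}$ and $\mu_{X(f)}$ be the empirical distributions of $t(c)$ and $e(c)$, and let $D$ be the total variation distance. The main theorem of \cite{SW}, completed in \cite{CS}, provides probability measures $\mu_{\Cc,n,\alpha}$ and $\mu_{X,n,\alpha}$ of full support such that for every $\eps>0$
\begin{equation}\label{eq:SW}
p_T(\eps):=\prob\left\{\max\left[D(\mu_{\Cc(f)},\mu_{\Cc,n,\alpha}),D(\mu_{X(f)},\mu_{X,n,\alpha})\right]>\eps\right\}\longrightarrow0 .
\end{equation}

We work with one measure that records both distributions and the number of components. The \emph{depth} of a nodal domain $\omega$ is $\sup_\omega|f|$ (cf.\ \cite{BP}). A component is \emph{$\kappa$-deep} if both adjacent domains have depth $>\kappa$. With $v_T=T^n\vol(\M)$, put
\[
\lambda_f^\kappa=\frac1{v_T}\sum_{c\ \kappa\text{-deep}}\delta_{(t(c),e(c))}\in\ell^1:=\ell^1(H(n-1)\times\Tc),\qquad\lambda_f=\lambda_f^0 .
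\]
Thus $\lambda_f$ counts all components. We write $|\cdot|$ for the norm of $\ell^1$.

\subsection{Statement of the main results}

A family $\lambda$ of random elements of $\ell^1$ \emph{obeys the large deviation principle with rate $J$} if for every Borel set $B\subseteq\ell^1$
\[
-\inf_{B^\circ}J\le\liminf_{T\to\infty}\frac1d\log\prob\{\lambda\in B\}\le\limsup_{T\to\infty}\frac1d\log\prob\{\lambda\in B\}\le-\inf_{\overline B}J .
\]
The typical value of $\lambda_f$ is a measure $\lambda_{n,\alpha}$, defined in \S\ref{sec:intens}.

\begin{theorem}\label{thm:ldp}
There are an at most countable set $\Xc_n\subset(0,1)$ and, for each $\alpha\in[0,1)\setminus\Xc_n$, a function $J_{n,\alpha}:\ell^1\to[0,\infty]$ depending only on $n$ and $\alpha$, with the following properties. It is convex, has compact sublevel sets, and vanishes only at $\lambda_{n,\alpha}$. Moreover:
\begin{enumerate}
\item If $\M$ is a round sphere of any dimension, or a surface with a real-analytic metric, then $\lambda_f$ obeys the large deviation principle with rate $J_{n,\alpha}$.
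\item For every smooth $\M$ and every $A>0$, so does $\lambda_f^\kappa$ with $\kappa=T^{-A}$.
\end{enumerate}
\end{theorem}

The next theorem has no exceptional values of $\alpha$. Call the cut-off $\kappa$ \emph{admissible} in either of two situations:
\begin{itemize}
\item $\kappa=T^{-A}$ with $A>0$, and $\eta\le T(\log T)^{-n}$ if $\alpha=1$;
\item $\kappa=0$, $\alpha<1$, and $\M$ is a round sphere or an analytic surface.
\end{itemize}

\begin{theorem}\label{thm:rate}
Let $\M$ be smooth, $0\le\alpha\le1$ and $\eps>0$.
\begin{enumerate}
\item We have $\prob\{|\lambda_f-\lambda_{n,\alpha}|>\eps\}=O(T^{-\infty})$ and $p_T(\eps)=O(T^{-\infty})$.
\item If $\kappa$ is admissible and $\eps<|\lambda_{n,\alpha}|$, there are $c,C>0$ such that for large $T$
\[
e^{-Cd}\le\prob\{|\lambda_f^\kappa-\lambda_{n,\alpha}|>\eps\}\le e^{-cd}.
\]
\end{enumerate}
\end{theorem}

For large $A$ the cut-off $T^{-A}$ removes nothing with probability tending to one, so one might expect it to be unnecessary. This is false.

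\begin{theorem}\label{thm:counter}
Let $0\le\alpha<1$.
\begin{enumerate}
\item Let $n\ge2$, and let $\psi(T)\to\infty$ arbitrarily slowly. There is a smooth metric on $S^n$ for which, along a sequence $T\to\infty$,
\[
\prob\left\{|\Cc(f)|\ge T^{n+1}\text{ and }\mu_{X(f)}(\text{one-vertex tree})\ge1-T^{-1}\right\}\ge T^{-\psi(T)} .
\]
In particular $p_T(\eps)\ge T^{-\psi(T)}$ for small $\eps$, and Theorem \ref{thm:rate}(1) is optimal.
\item Let $n\ge8$. There is a real-analytic metric on the $n$-torus for which, along a sequence $T\to\infty$,
\[
\prob\{|\Cc(f)|\ge T^{n+1/3}\}\ge\exp(-CT^{n-1/6})=e^{-o(d)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether $\Xc_n$ is empty. It comes from the two sharp edges of the band; see \cite{BD} for large deviation principles that fail because of a discontinuous spectral density. For $\alpha\in\Xc_n\cup\{1\}$ we determine the exponential order but not the constant. We also leave open Theorem \ref{thm:ldp}(1) for analytic metrics in dimensions $3\le n\le7$.
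\end{remark}

\subsection{Applications}

Theorem \ref{thm:ldp} gives the logarithmic asymptotics of \eqref{eq:SW}.

\begin{corollary}\label{cor:disc}
In the setting of Theorem \ref{thm:ldp}(1) there is $\eps_0>0$ such that for all but countably many $\eps\in(0,\eps_0)$
\[
p_T(\eps)=\exp\big(-(K_{n,\alpha}(\eps)+o(1))\,d\big),\qquad0<K_{n,\alpha}(\eps)<\infty,
\]
where $K_{n,\alpha}$ does not depend on $\M$.
\end{corollary}

The round sphere with $\alpha=0$ is the model used in \cite{SW} for a random real algebraic hypersurface, and it is covered in every dimension. By contraction, the number of components alone obeys a large deviation principle, with a convex rate that vanishes only at the Nazarov--Sodin value.

Only polynomially many spaces $\Ec$ occur as $T$ runs over a unit interval. Hence Theorem \ref{thm:rate}(1) and the Borel--Cantelli lemma make the convergence in \eqref{eq:SW} almost sure on every $\M$, however the ensembles are coupled. This was left open in \cite[\S3.1]{SW}.

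\subsection{Outline of the paper}

Section \ref{sec:conv} collects standard facts. In \S\ref{sec:model} we define a rate function for stationary fields on $\R^n$. In \S\ref{sec:local} we show that it governs the law of $f$ seen from a random point of $\M$. This is a process-level principle in the spirit of \cite{DV,SZ}, for local limits in the sense of \cite{ABL}.

Nodal counts are not continuous functions of that law, since many domains may crowd into a small volume. Proposition \ref{prop:small} says that such crowding is superexponentially unlikely. We deduce Theorems \ref{thm:ldp} and \ref{thm:rate} from it in \S\ref{sec:glue}, and prove it in \S\ref{sec:shallow}. Each shallow domain contains a point where $f$ and $\nabla f$ are small, and we show that many of these conditions are independent, however the points cluster. The tools are B\'ezoutians and a variant of the directional Chebyshev constants of Zaharjuta \cite{Za}.

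Theorem \ref{thm:counter} is proved in \S\ref{sec:counter}. Smooth metrics for which a sum of eigenfunctions has very many nodal domains are known from \cite{BLS,BCH}. Our task is to make such sums likely.

\section{Basic conventions}\label{sec:conv}

\subsection{Scaling and local limits}

Unless we say otherwise, distances, volumes, derivatives and $\Delta$ refer to $\M_T$, which is $\M$ with lengths multiplied by $T$. Its volume is $v_T$. The norm $\|\cdot\|$ stays normalized, $\Pi$ is the orthogonal projection onto $\Ec$, and $\jet f=(f,\nabla f)$. A \emph{frame} $z=(x,e)$ is a point $x$ with an isometry $e:\R^n\to T_x\M_T$, and $dz$ is the natural probability measure on frames. Put
\[
f_z=f\circ\exp_x\circ\,e\in C^\infty(\R^n),\qquad L_f=\int\delta_{f_z}\,dz .
\]
Probability measures on $C^\infty(\R^n)$ carry the weak topology.

Let $G$ be the centred stationary Gaussian field whose spectral measure is the uniform probability measure on $\Ac_\alpha=\{\alpha\le|\xi|\le1\}$. By the local Weyl law (\cite{Ho}, \cite[\S2.1]{SW}), $f_z\to G$ in law in $C^\infty(\R^n)$, uniformly in $z$. In particular $\jet f(x)$ has covariance at least $2c_0$, for some $c_0>0$. Also $d\sim(2\pi)^{-n}|\Ac_\alpha|v_T$ if $\alpha<1$, while $d\asymp\delta v_T$ with $\delta=\eta/T$ if $\alpha=1$.

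Since $\|\Delta^jf\|\le\|f\|$ on $\Ec$, interior elliptic estimates give
\begin{equation}\label{eq:bern}
\int\|f_z\|^2_{C^m(B(R))}\,dz\le C_{m,R}\|f\|^2,\qquad\|f\|_{C^m(\M_T)}\le C_mT^{n/2}\|f\| .
\end{equation}
Chernoff's bound gives
\begin{equation}\label{eq:chi}
\prob\{\|f\|^2>K\}\le e^{-d(K-1-\log K)/2}\qquad(K>1).
\end{equation}
Let $\Pc_\alpha$ be the set of laws of smooth random fields $F$ on $\R^n$ that are invariant under rigid motions, have $\E F(0)^2<\infty$, and have spectral measure supported in $\Ac_\alpha$.

\begin{lemma}\label{lem:compact}
For each $K$, the measures $L_f$ with $\|f\|\le K$ lie in a compact set, and their limits as $T\to\infty$ belong to $\Pc_\alpha$. The set $\{P\in\Pc_\alpha:\E F(0)^2\le K^2\}$ is compact.
\end{lemma}

\begin{proof}
Tightness follows from \eqref{eq:bern}, and $L_f$ is rotation invariant. Parallel transport of frames along geodesics preserves $dz$, and composes $f_z$ with a map that converges to a translation. So the limits are stationary. By Fatou's lemma they satisfy $\E|q(-\Delta)F(0)|^2\le K^2\max_{[\alpha^2,1]}q^2$ for all polynomials $q$, which confines the spectrum to $\Ac_\alpha$. The last claim is proved in the same way.
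\end{proof}

\subsection{Entropy}

Write $\Ent(X|Y)$ for the relative entropy of the law of $X$ with respect to that of $Y$. For every Borel set $B$,
\begin{equation}\label{eq:entineq}
\prob\{X\in B\}\log\big(1/\prob\{Y\in B\}\big)\le\Ent(X|Y)+\log2 .
\end{equation}
Let $X$ be a square integrable vector in a Euclidean space and $N$ an independent standard Gaussian vector. The integrated de Bruijn identity \cite{Ba,Ve} states that
\begin{equation}\label{eq:bruijn}
\Ent(X|N)=\frac12\int_0^\infty\E\Big|\E\big[X-\sqrt sN\,\big|\,\sqrt sX+N\big]\Big|^2\frac{ds}{(1+s)^2}.
\end{equation}

\subsection{Polynomial approximation}\label{sec:poly}

Let $k,M\ge1$. If $|\partial^\beta h|\le MC^{|\beta|}$ for all $\beta$ on a cube of side $O(k)$, then by Taylor's formula $h$ is within $e^{-5k}$ in $C^1$ of a polynomial of degree $O(k+\log M)$.

By the Milnor--Thom bound \cite{Mi}, for a polynomial $p$ of degree at most $D$ the set $\{|p|>t\}$ meets an $m$-dimensional cube in $O(D^m)$ components. If $|h-p|\le t$ on the cube, each of these lies in a single nodal domain of $h$.

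\section{Scale-invariant model}\label{sec:model}

\subsection{The rate function}

Let $F$ have law $P\in\Pc_\alpha$ and be independent of $G$, and put $Y_s=\sqrt sF+G$. Define
\[
I_\alpha(P)=\frac12\int_0^\infty\frac{i_P(s)\,ds}{(1+s)^2},\qquad i_P(s)=\E\Big|\E\big[F(0)-\sqrt sG(0)\,\big|\,Y_s\big]\Big|^2,
\]
where we condition on the whole field $Y_s$. Off $\Pc_\alpha$ set $I_\alpha=\infty$. Note that
\begin{equation}\label{eq:var}
i_P(s)=\sup_\Psi\E\big[2(F(0)-\sqrt sG(0))\Psi(Y_s)-\Psi(Y_s)^2\big],
\end{equation}
the supremum being over bounded continuous $\Psi$.

\begin{lemma}\label{lem:I}
The function $I_\alpha$ is convex, has compact sublevel sets, and vanishes only at the law $P_G$ of $G$.
\end{lemma}

\begin{proof}
Let $v=\E F(0)^2$. Projecting on $Y_s(0)$ gives $i_P(s)\ge s(v-1)^2/(1+sv)$, whence $I_\alpha(P)\ge\frac12(v-1-\log v)$. The expectation in \eqref{eq:var} is linear in $P$, and it is continuous on sets where $v$ is bounded. With Lemma \ref{lem:compact} and Fatou's lemma this gives the first two claims.

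Clearly $I_\alpha(P_G)=0$. The $s$-derivative of $Y_s/\sqrt{1+s}$ is a multiple of $F-\sqrt sG$. So if $i_P=0$ almost everywhere, the finite-dimensional characteristic functions of $Y_s/\sqrt{1+s}$ do not depend on $s$. Letting $s\to0$ and $s\to\infty$ gives $P=P_G$.
\end{proof}

\subsection{The edges of the band}

For $\alpha<1$ call $P\in\Pc_\alpha$ \emph{interior} if its spectral measure does not charge $\partial\Ac_\alpha$. For an open set $U$, let $I^\circ_\alpha(U)$ be the infimum of $I_\alpha$ over the interior laws in $U$. Define $\Xc_n$ as the set of $\alpha\in[0,1)$ for which $I_\alpha^\circ(U)>\inf_UI_\alpha$ for some open $U$.

\begin{lemma}\label{lem:edge}
The set $\Xc_n$ is at most countable and does not contain $0$.
\end{lemma}

\begin{proof}
Let $I_\alpha(P)<\infty$, and suppose that $\vartheta\Ac_\alpha$ lies in the interior of $\Ac_{\alpha'}$. The Gaussian field belonging to $\alpha'$ can be written as $aG(\vartheta\,\cdot)+Z'$, where $a^2=|\vartheta\Ac_\alpha|/|\Ac_{\alpha'}|$ and $Z'$ is an independent Gaussian field. Let $P'$ be the law of $aF(\vartheta\,\cdot)+Z$, with $Z$ an independent copy of $Z'$. It is interior for $\alpha'$. Since $Z-\sqrt sZ'$ is independent of $(F,G,\sqrt sZ+Z')$, Jensen's inequality gives $I_{\alpha'}(P')\le I_\alpha(P)$. Moreover $P'\to P$ as $\alpha'\to\alpha$ and $\vartheta\to1$.

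Taking $\alpha'=\alpha=0$ and $\vartheta\uparrow1$ shows that $0\notin\Xc_n$. Any $\alpha\in\Xc_n$ satisfies $\inf_UI_\alpha<r<I^\circ_\alpha(U)$ for some rational $r$ and some $U$ in a fixed countable base. Taking $\vartheta=\sqrt{\alpha'/\alpha}$ gives $I^\circ_{\alpha'}(U)<r$ for all $\alpha'$ slightly smaller than $\alpha$. So the values of $\alpha$ belonging to a given pair $(U,r)$ are isolated from the left, and there are countably many.
\end{proof}

\subsection{Topology and nesting not leaking}\label{sec:intens}

Let $\omega_0=\omega_0(F)$ be the nodal domain containing the origin.

\begin{lemma}\label{lem:leak}
If $P\in\Pc_\alpha$, then with probability zero $\omega_0$ is unbounded and of finite volume.
\end{lemma}

\begin{proof}
Suppose that with probability $p>0$ it is unbounded and of volume at most $V$. Fix $R$. Call $x$ \emph{good} if its nodal domain has volume at most $V$ and contains a path in $B(x,r)$, of diameter $>\sqrt nR$, on which $|F|>\beta$. For suitable $r,\beta>0$ the origin is good with probability at least $p/2$. So with probability at least $p/4$ the good points fill a proportion $p/4$ of $[0,k]^n$. In that case at least $pk^n/4V$ domains meet the hyperplanes $\{u_i\in R\Z\}$, within $[-r,k+r]^n$, at a point where $|F|>\beta$.

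On this cube the variable $M=\sup_\gamma2^{-|\gamma|}\sup|\partial^\gamma F|$ has $\E M^2=O(k^n)$, by Sobolev's inequality. Hence, with probability tending to one as $k\to\infty$, the field $F$ is within $\beta/2$ there of a polynomial of degree $O(k)$. By \S\ref{sec:poly} the number of such domains is then $O((k/R)k^{n-1})$. Thus $p/V\le C/R$ for every $R$, a contradiction.
\end{proof}

Call $P\in\Pc_\alpha$ \emph{regular} if almost surely $\jet F$ has no zero. The outer boundary of a bounded domain then has a \emph{type} in $H(n-1)\times\Tc$, given by its diffeomorphism class and the tree of the domains inside it. Define
\[
\lambda(P)(\tau)=\E\left[\frac{\mathbf 1\{\omega_0\text{ is bounded, with outer boundary of type }\tau\}}{\vol\omega_0}\right],\qquad\lambda_{n,\alpha}=\lambda(P_G).
\]
This is linear in $P$, and $|\lambda(P)|=\E[1/\vol\omega_0]$ by Lemma \ref{lem:leak}.

Suppose that $F_j\to F$, that $\jet F$ has no zero and that $F(0)\ne0$. Then $\liminf\vol\omega_0(F_j)\ge\vol\omega_0(F)$. If $\omega_0(F)$ is bounded, then by stability of regular level sets the volumes converge and the types eventually agree. Consequently, if regular laws $P_j$ converge to a regular $P$, then for all $\tau$ and all $\xi>0$
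\begin{equation}\label{eq:semi}
\liminf_j\lambda(P_j)(\tau)\ge\lambda(P)(\tau),\qquad\limsup_j\E_{P_j}\min\Big(\frac1{\vol\omega_0},\frac1\xi\Big)\le|\lambda(P)| .
\end{equation}

Let $g$ be a periodic trigonometric polynomial with frequencies in $\Ac_\alpha$, such that $\jet g$ has no zero. Let $P_{g,t}$ be the law of $g+tG$, after a uniformly random translation and orthogonal transformation of $g$. It is regular by Bulinskaya's lemma.

\begin{lemma}\label{lem:periodic}
We have $I_\alpha(P_{g,t})<\infty$ for $t>0$, and $\lambda(P_{g,t})\to\lambda(P_{g,0})$ in $\ell^1$ as $t\to0$.
\end{lemma}

\begin{proof}
Conditioning also on the position of $g$ gives $2I_\alpha(P_{g,t})\le\E g(0)^2+t^2-1-\log t^2$.

Let $|g|+|\nabla g|\ge\beta>0$. By the Kac--Rice formula, the critical points $x$ of $g+tG$ with $t\|G\|_{C^1(B(x,1))}>\beta/4$ have intensity $O(t^{-n}e^{-c/t^2})$. At any other critical point $|g|\ge3\beta/4$, so its nodal domain has volume at least some fixed $\xi>0$. Every bounded domain contains a critical point, so the domains of volume $<\xi$ have intensity $o(1)$. Now apply \eqref{eq:semi} and Scheff\'e's lemma.
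\end{proof}

\section{Local statistics on $\M$}\label{sec:local}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Let $0\le\alpha\le1$. Along a sequence $T\to\infty$, let $B_T\subseteq\{\|f\|\le K\}$ be events on which $L_f\to P$ uniformly. Then $\limsup d^{-1}\log\prob(B_T)\le-I_\alpha(P)$.
\end{proposition}

\begin{proof}
Let $h$ be independent of $f$ and have the law of $f$ conditioned on $B_T$. Then $\Ent(h|f)=-\log\prob(B_T)$. The function $f$ is a standard Gaussian vector for the norm $\sqrt d\,\|\cdot\|$, so \eqref{eq:bruijn} applies. With $y=\sqrt sh+f$ we have, for bounded continuous $\Psi$,
\[
\E\big\|\E[h-\sqrt sf\,|\,y]\big\|^2\ge\int\E\big[2(h_z(0)-\sqrt sf_z(0))\Psi(y_z)-\Psi(y_z)^2\big]\,dz .
\]
For random $z$ the pair $(h_z,f_z)$ converges in law to $P\otimes P_G$, and its value at $0$ is bounded in $L^2$. By \eqref{eq:var} the lower limit of the left side is at least $i_P(s)$. Fatou's lemma finishes the proof.
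\end{proof}

\subsection{The lower bounds}

\begin{proposition}\label{prop:lower}
If $\alpha\in[0,1)\setminus\Xc_n$ and $U$ is open, then $\liminf d^{-1}\log\prob\{L_f\in U\}\ge-\inf_UI_\alpha$.
\end{proposition}

\begin{proof}
Let $P\in U$ be interior with $I_\alpha(P)<\infty$, and let $F$ have law $P$. By \eqref{eq:entineq} it suffices to construct a random $f'\in\Ec$ with $\Ent(f'|f)\le(I_\alpha(P)+o(1))d$ and $L_{f'}\to P$ in probability.

\emph{One cube.} Let $Q$ be the centred cube of side $L=\sqrt T$, and let $m=(2\pi)^{-n}|\Ac_\alpha|$. Give $L^2(Q)$ the squared norm $m\int_Q|\cdot|^2$. Let $V$ be the subspace of real trigonometric polynomials with frequencies in $\Ac_\alpha\cap(2\pi/L)\Z^n$, and let $\Pi_V$ be the projection onto it. Then $\dim V\sim mL^n$. A plane wave with frequency in the interior of $\Ac_\alpha$ has all but a proportion $o(1)$ of its mass in $V$. Hence $\E\int_Q|F-\Pi_VF|^2=o(L^n)$, and likewise for $G$.

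By Plancherel's theorem the covariance of $\Pi_VG$ is at most the identity. So there is an independent Gaussian $Z'\in V$ for which $N=\Pi_VG+Z'$ is standard, and $\E\int_Q|Z'|^2=o(L^n)$. Put $X=\Pi_VF+Z$, with $Z$ an independent copy of $Z'$. Since $Z-\sqrt sZ'$ is independent of $(F,G,\sqrt sZ+Z')$, the conditional expectation in \eqref{eq:bruijn} is a conditional expectation of $\Pi_V\E[F-\sqrt sG\,|\,Y_s]$. By stationarity,
\begin{equation}\label{eq:block}
\Ent(X|N)\le mL^nI_\alpha(P).
\end{equation}

\emph{Gluing.} Fill $\M_T$, up to volume $o(v_T)$, with disjoint images of $Q$ under exponential maps. Transplanting functions and multiplying by a factor $1+o(1)$ gives an isometry $\iota$ of $\bigoplus L^2(Q)$ into $(L^2(\M),\sqrt d\,\|\cdot\|)$. Let $(F_i,X_i)$ be independent copies of $(F,X)$, one for each cube, and let $u=\iota(F_i)$. We claim that
\begin{equation}\label{eq:inband}
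\E\|u-\Pi u\|^2\to0 .
\end{equation}
Let $q(t)=t$ if $\alpha=0$, and otherwise let $q$ map $[\alpha^2,1]$ affinely onto $[-1,1]$. Then $\|u-\Pi u\|\le\|q(-\Delta)^pu\|$ for smooth $u$ and every $p$. At the price of an arbitrarily small error we may assume that $|q(|\xi|^2)|\le1-\eps$ on the spectrum of $F$. We may also replace $u$ by the transplant of the $\chi(\cdot/L)F_i$, for a fixed smooth cut-off $\chi$. The derivatives of $\chi(\cdot/L)$ tend to zero, and the metric on $Q$ tends to the Euclidean one. Therefore $\E\|q(-\Delta)^pu\|^2\le(1-\eps)^{2p}\E F(0)^2+o(1)$ for each fixed $p$, which proves \eqref{eq:inband}.

Let $\Pi'$ be the projection onto $\iota(\bigoplus V)$, and with $f$ independent put
\[
f'=\Pi\iota(X_i)+(\Pi-\Pi\Pi'\Pi)^{1/2}f .
\]
If the $X_i$ were standard, $f'$ would have the law of $f$. So the data processing inequality and \eqref{eq:block} give the entropy bound. Applying \eqref{eq:inband} to $G$ shows that in the standard case the first summand has mean square norm $1-o(1)$. Hence the second has mean square norm $o(1)$, and $\E\|f'-u\|^2\to0$.

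For a bounded Lipschitz function $\Psi$ on $L^2(B(R))$, the law of large numbers over the cubes gives $\int\Psi(u_z)dz\to\int\Psi\,dP$ in probability. The same then holds for $f'$. Such functions separate measures, so Lemma \ref{lem:compact} gives $L_{f'}\to P$.
\end{proof}

\begin{proposition}\label{prop:plane}
Let $0\le\alpha\le1$, $g(u)=\cos\big(\frac{1+\alpha}2u_1\big)$ and $t>0$. There is $C$ such that every neighbourhood $U$ of $P_{g,t}$ has $\prob\{L_f\in U\}\ge e^{-Cd}$ for large $T$.
\end{proposition}

\begin{proof}
Let $\vartheta T$ be the midpoint of the band, and let $u=\chi\cos(\vartheta\dist(x_0,\cdot))$, where $\chi\in C^\infty(\M)$ vanishes near $x_0$ and its cut locus. Then $(\Delta+\vartheta^2)u=O_\chi(1/T)$. The width of the band tends to infinity, so $\|u-\Pi u\|\to0$. Let $\chi\uparrow1$ almost everywhere sufficiently slowly, and put $f'=\Pi u+tf$. Then $\Ent(f'|f)=O(d)$ and $\E L_{f'}\to P_{g,t}$. For $\Psi$ as above, $\int\Psi\,dL_{f'}$ is a Lipschitz function of $f$ by \eqref{eq:bern}, so it has variance $O(1/d)$. Hence $L_{f'}\to P_{g,t}$ in probability, and \eqref{eq:entineq} applies.
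\end{proof}

\section{Proof of Theorems \ref{thm:ldp} and \ref{thm:rate}: from local statistics to nodal counts}\label{sec:glue}

The following proposition is proved in \S\ref{sec:shallow}.

\begin{proposition}\label{prop:small}
Let $\kappa$ be admissible and $K>0$. There are events $\Omega_T$, with $\prob(\Omega_T^c)\le e^{-Kd}$ for large $T$, on which $\|f\|$ is uniformly bounded, $\jet f$ has no zero, and
\begin{gather}
\lim_{\xi\to0}\limsup_{T\to\infty}\sup_{f\in\Omega_T}v_T^{-1}\,\#\{\text{domains of depth}>\kappa\text{ and volume}<\xi\}=0,\label{eq:small1}\\
\lim_{\beta\to0}\limsup_{T\to\infty}\sup_{f\in\Omega_T}L_f\Big\{F:\inf_{B(1)}|\jet F|<\beta\Big\}=0.\label{eq:small2}
\end{gather}
For $\alpha=1$, $\kappa=T^{-A}$ and arbitrary $\eta$, the same holds with $\prob(\Omega_T^c)=O(T^{-\infty})$. In all cases, if $A$ is large, then with probability $1-O(T^{-A/2})$ every domain has depth $>T^{-A}$.
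\end{proposition}

\begin{lemma}\label{lem:cont}
If $f\in\Omega_T$ and $L_f\to P$ along a sequence $T\to\infty$, then $P$ is regular and $\lambda_f^\kappa\to\lambda(P)$ in $\ell^1$.
\end{lemma}

\begin{proof}
Regularity follows from \eqref{eq:small2} and stationarity. A family of domains is counted by integrating $1/\vol\omega_x$ over its union, where $\omega_x$ is the domain of $x$. The metric in the coordinates of $f_z$ tends to the Euclidean one, so the argument for \eqref{eq:semi} applies to $L_f$.

First it gives $\liminf\lambda_f^\kappa(\tau)\ge\lambda(P)(\tau)$. Indeed, a small perturbation of a compact regular component is $\kappa$-deep for large $T$. Also, if $\lambda(P)(\tau)>0$ then the number of domains tends to infinity, so the inner tree is the smaller side.

Next, $X(f)$ has at most $b_1(\M)$ independent cycles. So the number of $\kappa$-deep components exceeds the number of domains of depth $>\kappa$ by at most $b_1(\M)$. The second part of \eqref{eq:semi} and \eqref{eq:small1} now show that $\limsup|\lambda_f^\kappa|$ is finite and at most $|\lambda(P)|$. Scheff\'e's lemma completes the proof.
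\end{proof}

\begin{lemma}\label{lem:closed}
Let $B\subseteq\ell^1$ be closed, and suppose that $\limsup d^{-1}\log\prob(\{\lambda_f^\kappa\in B\}\cap\Omega_T)\ge-r$. Then some regular $P$ has $I_\alpha(P)\le r$ and $\lambda(P)\in B$.
\end{lemma}

\begin{proof}
Cover the compact set of Lemma \ref{lem:compact} by finitely many small balls, and let their radius tend to zero slowly. Along a subsequence we obtain a law $P$ and events $B_T\subseteq\{\lambda^\kappa_f\in B\}\cap\Omega_T$, of probability at least $e^{-(r+o(1))d}$, on which $L_f\to P$ uniformly. Apply Proposition \ref{prop:upper} and Lemma \ref{lem:cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp} assuming Proposition \ref{prop:small}]
Let $\alpha\in[0,1)\setminus\Xc_n$ and $I_\alpha(P)<K$. By Proposition \ref{prop:lower}, every neighbourhood $U$ of $P$ satisfies
\begin{equation}\label{eq:both}
\prob(\{L_f\in U\}\cap\Omega_T)\ge e^{-(I_\alpha(P)+o(1))d}.
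\end{equation}
Thus $P$ is a limit of measures $L_f$ with $f\in\Omega_T$, and in particular it is regular. Define
\[
J_{n,\alpha}(\lambda)=\inf\{I_\alpha(P):\lambda(P)=\lambda\}.
\]
Lemma \ref{lem:cont} and a diagonal argument show that $P\mapsto\lambda(P)$ is continuous on $\{I_\alpha<K\}$. So $J_{n,\alpha}$ inherits the stated properties from Lemma \ref{lem:I}.

The upper bound is Lemma \ref{lem:closed}, since $K$ is arbitrary. For the lower bound, let $O$ be a neighbourhood of $\lambda(P)$. By Lemma \ref{lem:cont} there is a neighbourhood $U$ of $P$ with $\{L_f\in U\}\cap\Omega_T\subseteq\{\lambda_f^\kappa\in O\}$ for large $T$. Now use \eqref{eq:both}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate} assuming Proposition \ref{prop:small}]
By Lemma \ref{lem:I} and Lemma \ref{lem:closed} with $r=0$,
\[
\prob(\{|\lambda_f^\kappa-\lambda_{n,\alpha}|\ge\eps\}\cap\Omega_T)\le e^{-cd}.
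\]
This gives the upper bound in (2). Taking $\kappa=T^{-A}$ with $A$ arbitrarily large, it also gives the first claim of (1). Comparison with \cite{NS2} and \eqref{eq:SW} shows that $|\lambda_{n,\alpha}|>0$, and that the normalized marginals of $\lambda_{n,\alpha}$ are $\mu_{\Cc,n,\alpha}$ and $\mu_{X,n,\alpha}$. The bound on $p_T(\eps)$ follows.

A plane wave $g$ has $\lambda(P_{g,0})=0$. By Lemma \ref{lem:periodic}, $|\lambda(P_{g,t})-\lambda_{n,\alpha}|>\eps$ for small $t$. Proposition \ref{prop:plane} and Lemma \ref{lem:cont}, with $K$ large, give the lower bound in (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Let $O_\eps$ be the set of nonzero $\lambda\ge0$ with a normalized marginal at distance $>\eps$ from the corresponding universal law. It is a relatively open cone. Put $K(\eps)=\inf_{O_\eps}J_{n,\alpha}$. This is positive because $\lambda_{n,\alpha}\notin\overline{O_\eps}$.

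The radial solution of $\Delta g+g=0$ on $\R^n$ has a regular compact nodal component. Approximate it by a trigonometric polynomial $g$ with rational unit frequencies. By Sard's theorem we may assume that $\jet g$ has no zero. Then $\lambda(P_{g,0})$ is nonzero and finitely supported, whereas $\mu_{X,n,\alpha}$ has infinite support. So Lemma \ref{lem:periodic} gives $K(\eps)<\infty$ for small $\eps$.

For such $\eps$, convexity along rays gives $K(\eps)\le J_{n,\alpha}(0)$. Since $\overline{O_\eps}\subseteq O_{\eps'}\cup\{0\}$ for $\eps'<\eps$, the two bounds of Theorem \ref{thm:ldp} agree at every continuity point of the monotone function $K$.
\end{proof}

\section{Proof of Proposition \ref{prop:small}: an estimate on the number of shallow domains}\label{sec:shallow}

By \eqref{eq:chi} we may restrict throughout to $\|f\|\le K_1$, with $K_1$ depending on $K$. Constants may depend on $K_1$ and $A$. We fix
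\[
\theta=\frac1{4n+4},\qquad\zeta=\frac1{100n},
\]
and $k$ denotes a parameter exceeding a large constant $k_0$.

\subsection{Spread sets}

Fix an $e^{-(1+\theta)k}$-net $\mathcal N_k$ of $\M_T$ with $O(v_Te^{n(1+\theta)k})$ points. Call a point of the net \emph{singular} if $|\jet f|\le Ce^{-k}$ there. Suppose that $|\jet f|=O(e^{-k})$ at some point of $\M_T$, and that the $C^2$-norm of $f$ nearby is at most $e^{\theta k}$. Then the closest point of the net is singular.

\begin{definition}
A set $X\subseteq\mathcal N_k$ is \emph{$r$-spread} if, given the values of $\jet f$ at any fewer than $r$ points of $X$, the conditional covariance of $\jet f(x)$ is at least $e^{-\theta k}$ for at least half of the $x\in X$. This is a deterministic property of $X$.
\end{definition}

\begin{lemma}\label{lem:markov}
The probability that some $r$-spread set $X$ with $|X|\ge e^{-\theta k}v_T$ consists of singular points is at most $e^{-kr/2}$.
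\end{lemma}

\begin{proof}
We may round $r$ up to an integer. Consider the $r$-tuples in $\mathcal N_k$ in which each jet has conditional covariance at least $e^{-\theta k}$ given the earlier ones. Each consists of singular points with probability at most $(Ce^{-(n+1)(1-\theta/2)k})^r$. On the event in question at least $(e^{-\theta k}v_T/2)^r$ of them do. Markov's inequality gives the bound $(Ce^{-k+3(n+1)\theta k/2})^r=(Ce^{-5k/8})^r$.
\end{proof}

Taking $k=A\log T$, a single point $X$ and $r=1$, and using \eqref{eq:bern}, we obtain the last assertion of Proposition \ref{prop:small}. We shall use two criteria.

\smallskip
\noindent\textbf{(S1)} \emph{Let $\Gamma$ be the covariance matrix of $(\jet f(x))_{x\in X}$. If the sum of its $(n+1)r$ largest eigenvalues is at most $c_0|X|/2$, then $X$ is $r$-spread.}

Indeed, conditioning subtracts from $\Gamma$ a matrix between $0$ and $\Gamma$ of rank at most $(n+1)r$. Its trace is at most $c_0|X|/2$, so at least half of its diagonal blocks are at most $c_0$.

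\smallskip
\noindent\textbf{(S2)} \emph{Suppose that for each $y\in X$ and each unit vector $a\in\R^{n+1}$ there is $\varphi\in\Ec$ with}
\[
d\|\varphi\|^2\le\tfrac14e^{\theta k},\qquad\sum_{x\in X}|\jet\varphi(x)-a\mathbf 1_{x=y}|\le\tfrac12 .
\]
\emph{Then $X$ is $|X|/2$-spread.}

Indeed, a functional $\ell(f)=\sum_x\ell_x\cdot\jet f(x)$ has variance at least $\ell(\varphi)^2/(d\|\varphi\|^2)$. Choose $y$ with $|\ell_y|$ maximal and $a=\ell_y/|\ell_y|$. The variance is then at least $e^{-\theta k}\max_x|\ell_x|^2$. So each jet has conditional covariance at least $e^{-\theta k}$ given all the others.

\subsection{Reduction to domains of a given order}\label{sec:cubes}

Fix a finite atlas of $\M$ and dilate it by $T$. We take it analytic if the metric is analytic, and stereographic on the round sphere. Let $c_1$ be a small constant and $R=\min(k,c_1T)$. Cover $\M_T$ with bounded overlap by $O(v_TR^{-n})$ coordinate cubes $Q$ of side $R$. We need a polynomial $p$ with
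\begin{equation}\label{eq:approx}
\|f-p\|_{C^1(3Q)}\le e^{-4k}.
\end{equation}

\emph{Smooth metrics, $k=O(\log T)$.} Compactly supported smooth functions of $\Delta$ are semiclassical pseudodifferential operators \cite[Ch.~14]{Zw}. So in a chart $f$ differs by $O(T^{-\infty})$ in $C^2$ from a function $f^\flat$ on $\R^n$ with bounded spectrum and $\int|f^\flat|^2\le Cv_T$. For a large $C$ put $M_Q=1+\sup_\beta C^{-|\beta|}\sup_{4Q}|\partial^\beta f^\flat|$. Sobolev's inequality gives
\begin{equation}\label{eq:MQ}
\sum_QM_Q^2\le Cv_T .
\end{equation}
By \S\ref{sec:poly}, \eqref{eq:approx} holds with $\deg p=O(k+\log M_Q)$. Call $Q$ \emph{tame} if $M_Q\le e^{\theta k/2}$.

\emph{Analytic metrics, $k\ge C\log T$.} Apply the interior analytic estimates \cite{MN} to the harmonic function $\cosh(s\sqrt{-\Delta})f$ on $\M_T\times\R$, in balls of radius $\min(|\beta|,cT)$. They give
\begin{equation}\label{eq:analytic}
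|\partial^\beta f|\le T^nC^{|\beta|}(1+|\beta|/T)^{|\beta|}\|f\|\qquad(f\in\Ec).
\end{equation}
So \eqref{eq:approx} holds with $\deg p=O(k)$. Here we call all cubes tame.

\emph{The round sphere, $k>c_1T$.} In this case we use an exact representation in place of \eqref{eq:approx}. The product $p=(1+|u/T|^2)^lf$ is a polynomial of degree $O(T)$ for some $l=O(T)$. The factor lies between $1$ and $e^{CT}$ and has bounded logarithmic gradient. Only $O(T^{n-1})$ domains meet the boundaries of these cubes $3Q$, which do not depend on $k$. We set those domains aside once and for all.

\smallskip
Assign each domain to a cube containing a point where $|f|$ attains its maximum over the domain. By \S\ref{sec:poly}, a cube receives $O((\deg p)^n)$ domains of depth $>e^{-2k}$. Say that a domain has \emph{order $k$} if its depth lies in $(e^{-2k},e^{-k}]$, and let $N_k$ be the number of these.

\begin{proposition}\label{prop:order}
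Let $\kappa$ be admissible, $k\ge k_0$ and $e^{-k}>\kappa$. Then
\[
\prob\{\|f\|\le K_1,\ N_k\ge k^{-\zeta}v_T\}\le\exp(-k^\zeta d).
\]
For $\alpha=1$, $\kappa=T^{-A}$ and arbitrary $\eta$, this probability is $O(T^{-\infty})$ uniformly in $k$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:small} assuming Proposition \ref{prop:order}]
Suppose that
\begin{equation}\label{eq:unstable}
L_f\{\textstyle\inf_{B(1)}|\jet F|<e^{-k}\}>k^{-\zeta}.
\end{equation}
By \eqref{eq:bern} there is then a $1$-separated set $X$ of at least $ck^{-\zeta}v_T$ singular points. Also by \eqref{eq:bern}, $\sum_X|\jet\varphi|^2\le Cv_T\|\varphi\|^2$ on $\Ec$, that is, $\|\Gamma\|\le Cv_T/d$. By (S1), $X$ is $ck^{-\zeta}d$-spread. So \eqref{eq:unstable} has probability at most $\exp(-k^\zeta d)$.

Let $\Omega_T$ be the event that $\|f\|\le K_1$, that $\jet f$ has no zero, and that neither \eqref{eq:unstable} nor the event of Proposition \ref{prop:order} occurs for any relevant $k=2^jk_0$. For large $k_0$ it has the required probability, and \eqref{eq:small2} holds.

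Fix such a $k$. On $\Omega_T$ at most $(Ck^{-\zeta}+o(1))v_T$ domains have depth in $(\kappa,e^{-k}]$. A deeper domain of small volume $<\xi$ is assigned to a cube with $M_Q\ge ce^{-k}\xi^{-1/n}$. By \eqref{eq:MQ}, the sum of $(k+\log M_Q)^n$ over these cubes is $o(v_T)$ as $\xi\to0$. Letting $k\to\infty$ gives \eqref{eq:small1}.
\end{proof}

The rest of this section proves Proposition \ref{prop:order}. Assume that $N_k\ge k^{-\zeta}v_T$. By \eqref{eq:MQ}, the cubes that are not tame receive $O(k^ne^{-\theta k}v_T)$ of these domains, and we discard them.

\subsection{The monochromatic case}

Let $\alpha=1$. A tame cube receives $O(k^n)$ domains of order $k$. So there is a $k$-separated set $X$ of singular points with $|X|\ge ck^{-n-\zeta}v_T$.

Fix a small $\eps$. Choose a real Schwartz function $\chi\le\mathbf 1_{[-1,0]}$ with $\int\chi\ge1-\eps$ and $\widehat\chi$ compactly supported. One may take Selberg's minorant times a suitable function with values in $[0,1]$. Put
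\[
K'(x,y)=\frac1d\sum_j\Big[\chi\Big(\frac{t_j-T}\eta\Big)+\chi\Big(\frac{-t_j-T}\eta\Big)\Big]\phi_j(x)\phi_j(y),
\]
and let $\Gamma'$ be the matrix of its jets on $X$. Then $\Gamma-\Gamma'\ge0$, and the local Weyl law in unit windows bounds its trace by $C\eps|X|$.

The kernel $K'$ is a superposition of wave kernels over times $O(1/\delta)$, so it vanishes for $\dist(x,y)>C/\delta$. The Hadamard parametrix \cite[\S\S17.4--17.5]{Ho3} writes it, up to $O(1/d)$, as a finite sum of Euclidean kernels of radial multipliers with smooth coefficients. The decay of the Fourier transform of the sphere then bounds $K'$ and its jets by $C(1+\dist(x,y))^{-(n-1)/2}$. Hence $\|\Gamma'\|_{HS}^2\le C|X|(1+k^{-n}/\delta)$.

The sum in (S1) is at most $\sqrt{(n+1)r}\,\|\Gamma'\|_{HS}+C\eps|X|$. So $X$ is $r$-spread with
\[
r=c|X|\min(1,\delta k^n)\ge ck^{-\zeta}\min(k^{-n}v_T,d).
\]
Since $k\le A\log T$, Lemma \ref{lem:markov} gives both assertions of Proposition \ref{prop:order} for $\alpha=1$.

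\subsection{Some preparatory lemmas for $\alpha<1$}

Say that a finite set $X\subseteq\R^n$ has \emph{type $(D,b)$} if for each $y\in X$ some polynomial of degree at most $D$, with coefficients bounded by $e^b$, equals $1$ at $y$ and $0$ on $X\setminus\{y\}$. We identify $3Q$ with $[-1,1]^n$.

\begin{lemma}\label{lem:bezout}
Let $Q$ be tame and $\deg p\le D=O(k)$. Among the domains of order $k$ assigned to $Q$, all but $O(D^{n-1})$ contain a point of $3Q$ where $|\jet f|\le Ce^{-k}$. These points, one for each domain, can be chosen to form a set of type $(nD,Ck)$. The exceptional domains meet $\partial(3Q)$.
\end{lemma}

\begin{proof}
Each domain contains a component $U$ of $\{|p|>e^{-2k}/2\}\cap3Q$ on which $\max|p|\ge e^{-2k}-e^{-4k}$. Only $O(D^{n-1})$ of these meet $\partial(3Q)$. For $|v|\le e^{-3k}$, each of the others contains an extremum of $p(u)-v\cdot u$. At that point $\nabla p=v$, and so $|\jet f|\le Ce^{-k}$.

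By the area formula, the integral over $v$ of $\sum|\det\nabla^2p(u)|^{-1}$ is at most $2^n$, where the sum is over the solutions of $\nabla p(u)=v$ in the cube. So we can choose $v$ with $|\det\nabla^2p|\ge ce^{-3nk}$ at every solution.

Put $H(u,y)=\int_0^1\nabla^2p(y+t(u-y))\,dt$, so that $\nabla p(u)-\nabla p(y)=H(u,y)(u-y)$. For a solution $y$, the polynomial $\det H(u,y)/\det\nabla^2p(y)$ equals $1$ at $y$ and vanishes at the other solutions. Its coefficients are at most $e^{Ck}$, because $p$ has degree $O(k)$ and is bounded by $e^{Ck}$ on the cube.
\end{proof}

The bound $e^{Ck}$ is too large for (S2). The next lemma reduces it at a polynomial cost in the number of points.

\begin{lemma}\label{lem:reduce}
Let $X\subseteq[-1,1]^n$ have $N$ points and type $(D,C_0k)$, with $D\le C_0k$. Let $w\le k/\log k$ be a positive integer such that $kN/(w(w+D)^n\log k)$ exceeds a sufficiently large constant. Then $X$ has a subset of at least $cN/w^n$ points and of type $(D/w,Ck/w)$. This type persists when the points are moved by $O(e^{-k})$.
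\end{lemma}

\begin{proof}
Order the monomials $u^\beta$ by degree and then lexicographically. Let $\|q\|_1$ be the sum of the absolute values of the coefficients of $q$. For $0<\tau<1$ put
\[
m_\beta(\tau)=\log\min_q\,\max\big(\|q\|_1,\ \tau^{-1}\max_X|q|\big)\ge0,\qquad S_j(\tau)=\sum_{|\beta|\le j}m_\beta(\tau),
\]
where $q$ runs over $u^\beta$ plus combinations of earlier monomials. Using $u^\gamma q^w$ we get $m_{w\beta+\gamma}(\tau^w)\le w\,m_\beta(\tau)$. Summing over $\beta$ and $0\le\gamma_i<w$ gives
\begin{equation}\label{eq:submult}
S_D(\tau^w)\le w^{n+1}S_{D/w}(\tau).
\end{equation}
Let $V_j=(x^\beta)_{x\in X,|\beta|\le j}$. The norm defining $m_\beta$ is within a factor $k^C$ of the Hilbert norm with Gram matrix $1+\tau^{-2}V_j^*V_j$. By Gram--Schmidt,
\begin{equation}\label{eq:gram}
S_j(\tau)=\tfrac12\log\det(1+\tau^{-2}V_j^*V_j)+O((1+j)^n\log k).
\end{equation}

By hypothesis $V_D$ has $N$ singular values of size at least $e^{-2C_0k}$. Take $\tau=e^{-3C_0k/w}$. Then \eqref{eq:gram} gives $S_D(\tau^w)\ge C_0kN/2$. By \eqref{eq:submult}, \eqref{eq:gram} and the assumption on $w$,
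\[
\log\det(1+\tau^{-2}V_{D/w}^*V_{D/w})\ge ckN/w^{n+1}.
\]
The singular values of $V_{D/w}$ below $\tau$ contribute $O((1+D/w)^n)$ in total, which is negligible. Each of the others contributes $O(k/w)$. So $r\ge cN/w^n$ of them exceed $\tau$.

Restrict $V_{D/w}$ to the span of the corresponding singular vectors, and choose $r$ rows with maximal determinant. By Cramer's rule the other rows are combinations of these with coefficients at most $1$. So the chosen square matrix has least singular value at least $\tau/N$. This proves the claim, and its stability follows since $k^Ce^{-k}$ is much smaller than $\tau/N$ when $w>6C_0$. Smaller $w$ may be increased by a bounded factor.
\end{proof}

Finally we need to turn polynomials into elements of $\Ec$. We extend $\Pi$ complex linearly.

\begin{lemma}\label{lem:quasi}
Let $\alpha<1$. There are $\sigma,c_2>0$ with the following property. Let $y$ be a point in a chart, and let $\xi_0$ be a covector whose squared length at $y$ is $(1+\alpha^2)/2$. There is a cut-off $\chi$, equal to $1$ on $B(y,c_2T)$, such that for every bounded function $a$ with spectrum in $B(\sigma)$
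\[
\|(1-\Pi)(\chi ae^{i\xi_0\cdot u})\|_{C^1}\le\eps_T\|a\|_\infty .
\]
Here $\eps_T=O(T^{-\infty})$ for smooth metrics and $\eps_T=e^{-cT}$ for analytic metrics.
\end{lemma}

\begin{proof}
Let $\chi$ be supported in $B(y,2c_2T)$. For small $\sigma$ and $c_2$ the function is microlocalized in a compact subset of $\{\alpha<|\xi|<1\}$. So the smooth case follows from \cite[Ch.~14]{Zw}.

In the analytic case let $H=(-2\Delta-1-\alpha^2)/(1-\alpha^2)$, so that $|H|\ge1$ on $\Ec^\perp$. We have
\[
H(e^{i\xi_0\cdot u}v)=e^{i\xi_0\cdot u}\sum_{|\gamma|\le2}h_\gamma(u/T)\partial^\gamma v,
\]
where the $h_\gamma$ are uniformly analytic and $|h_0|\le Cc_2$ on the support of $\chi$. Put $[v]_m=\max_{|\beta|\le m}(2\sigma)^{-|\beta|}\|\partial^\beta v\|_\infty$. For $v$ supported there and $m\le c_3T$, Leibniz's rule gives
\[
\Big[\sum h_\gamma\partial^\gamma v\Big]_{m-2}\le C(c_2+\sigma+c_3/\sigma)[v]_m\le\tfrac12[v]_m ,
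\]
if the constants are small. For small $c_3$ we can choose $\chi$ with $|\partial^\beta\chi|\le\sigma^{|\beta|}$ for $|\beta|\le c_3T$ \cite[Theorem 1.4.2]{Ho3}. By Bernstein's inequality $[\chi a]_m\le\|a\|_\infty$. Hence $\|H^l(\chi ae^{i\xi_0\cdot u})\|\le2^{-l}\|a\|_\infty$ for $l=\lfloor c_3T/2\rfloor$, and Sobolev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:order} for $\alpha<1$}

Here $d\asymp v_T$. We take $c_1$ much smaller than $c_2$. For a point $y$ put
\[
b_y(u)=e^{i\xi_0\cdot(u-y)}\prod_{i=1}^n\operatorname{sinc}\Big(\frac{\sigma(u_i-y_i)}{nR}\Big)^{\lfloor R\rfloor},\qquad\operatorname{sinc}t=\frac{\sin t}t .
\]
Lemma \ref{lem:quasi} applies to $qb_y$ for every polynomial $q$ of degree at most $R/4$. There are four cases, and only the first occurs when $\kappa=T^{-A}$.

\smallskip
\emph{Case 1: $k\le c_1T$.} Discard the exceptional domains of Lemma \ref{lem:bezout}, which number $O(v_T/k)$. Discard also the cubes left with fewer than $ck^{n-\zeta}$ domains. Keep a family of cubes at mutual distances at least $C_1k$, with $C_1$ large, that carries a fixed proportion of the rest. In each cube apply Lemmas \ref{lem:bezout} and \ref{lem:reduce} with $w=\lceil k^\zeta\rceil$, and move the points to the net. We obtain a set $X$ of at least $ck^{-(n+1)\zeta}v_T$ singular points.

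Given $y\in X$ and a unit vector $a$, let $q$ be the square of the polynomial attached to $y$, times an affine factor chosen so that $\jet(qb_y)(y)=a$. Then $qb_y$ has zero jet at the other points of $X$ in the same cube. Its supremum and its $L^2(\R^n)$-norm are at most $e^{Ck/w}$. At distance $\varrho\ge C_1k/2$ from $y$, its jet is at most $e^{Ck/w}(C_1k/4\varrho)^{k/2}$. Since each cube has $O(k^n)$ points, the sum of these jets over the other cubes is exponentially small in $k$.

Take $\varphi=\operatorname{Re}\Pi(\chi qb_y)$. The error from Lemma \ref{lem:quasi}, summed over $X$, is at most $C\eps_Te^{Ck/w}v_T$. This is $o(1)$, because $k/w=o(\log T)$ in the smooth case and $k/w=o(T)$ in the analytic case. So (S2) applies, and Lemma \ref{lem:markov} bounds the probability by $\exp(-ck^{1-(n+1)\zeta}d)$.

\smallskip
In the remaining cases there are $O(1)$ cubes. We keep only one, which carries $N\ge ck^{-\zeta}T^n$ domains.

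\smallskip
\emph{Case 2: the round sphere, $k>c_1T$.} Now $D=O(T)$, and the exceptional domains have been set aside. Lemma \ref{lem:reduce} applies with $w=\lceil k^\zeta\rceil$, and gives $X$ and $q$ as before, with $j=\deg q=o(T)$. Normalize the sphere to have radius one, with stereographic coordinates $u/T=(x_1,\dots,x_n)/(1+x_{n+1})$. Then $(1+x_{n+1})^jq$ is a polynomial of degree at most $j$ in $x$. Multiply it by the spherical harmonic $\operatorname{Re}(x\cdot y+ix\cdot y')^l$, where $y'\perp y$ is a unit vector and $l=\lfloor(1+\alpha)T/2\rfloor$. The product lies in $\Ec$. After adjusting the affine factor it has exactly the jets required in (S2), and it is bounded by $e^{Ck/w}$. We conclude as in Case 1.

\smallskip
\emph{Case 3: an analytic surface, $c_1T<k\le T^{7/5}$.} Now $D=O(k)$, and the $O(k)$ exceptional domains are negligible. Take $w=\lceil k^{1+\zeta}/T\rceil$. Lemma \ref{lem:reduce} applies because $k^{2+2\zeta}\log k=o(T^3)$. Since $k/w=o(T)$, the construction of Case 1 works. We get $|X|\ge ck^{-2-3\zeta}T^4$, and so $k|X|/4\ge k^\zeta d$.

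\smallskip
\emph{Case 4: an analytic surface, $k>T^{7/5}$.} Losing a constant factor in $N$, assume that the maximum points lie within $c_4T/4$ of one point $y_0$, where $c_4$ is small. We may also assume that $N\le T^2$. Put $r=\lceil cN^{1/3}\rceil$ and $\varrho=e^{-\theta k/10r}$. By \eqref{eq:analytic}, on a ball of radius $\varrho T$ the function $f$ is within $e^{-4k}$ of a polynomial of degree $O(r)$. So such a ball contains $O(r^2)$ of the points. For small $c$ we can therefore pick $r$ of them at mutual distances at least $\varrho T$. Move these to the net to obtain $X$.

Write $b=b_{y_0}$, and let $\mathbb D$ be the complex polydisc of radius $c_4T$ about $y_0$. Given $y$ and $a$, products of linear factors give a polynomial $q_0$ of degree $<2r$ such that $q_0b$ has exactly the jets required in (S2). On $\mathbb D$ it satisfies $|q_0|\le e^{CT}(C/\varrho)^{3r}\le e^{\theta k/3}$.

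Lemma \ref{lem:quasi} is not accurate enough to be used directly, so we correct its error. For $q$ of degree $<2r$ in each variable, write $\Pi(\chi qb)=(q+\mathcal Rq)b$ near $y_0$. Relative to $\sup_{\mathbb D}|q|$, the error $b\,\mathcal Rq$ is at most $C^re^{-cT}$ at real points. By \eqref{eq:analytic} it is at most $e^{CT}$ on a complex neighbourhood of size $\asymp T$. For small $c_4$ the two-constants theorem bounds it by $e^{-cT/2}$ on $\mathbb D$, while $|b|\ge e^{-cT/4}$ there. So $\mathcal R$ has norm at most $e^{-cT/4}$ for the supremum norm on $\mathbb D$.

Let $\mathcal I$ be tensor product Hermite interpolation whose nodes in each variable are the coordinates of the points of $X$, each taken twice. It preserves jets on $X$, and Hermite's integral formula bounds its norm by $C^r$. Since $r=o(T)$, the equation $q+\mathcal I\mathcal Rq=q_0$ has a solution of norm at most $2e^{\theta k/3}$. Then $\varphi=\operatorname{Re}\Pi(\chi qb)$ satisfies (S2). Finally $T^{4/3}<k^{20/21}$, so
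\[
kr/4\ge ck^{1-\zeta/3}T^{2/3}\ge ck^{1/21-\zeta/3}T^2\ge k^\zeta d .
\]
Lemma \ref{lem:markov} completes the proof of Proposition \ref{prop:order}.\qed

\section{Proof of Theorem \ref{thm:counter}: metrics without exponential concentration}\label{sec:counter}

In both examples it is cheap to make $f$ nearly vanish to second order along a submanifold. A ripple in the metric then breaks this degenerate zero set into many domains.

\subsection{Smooth metrics}

\begin{lemma}\label{lem:step}
Let $g_0$ be a smooth metric on $S^n$ that is flat on a ball $B$, and let $m\ge1$. There is $C$ such that for some arbitrarily large $T$ there is a metric $g$ with the following properties. It equals $g_0$ off $B$, it satisfies $\|g-g_0\|_{C^m}\le1/T$ before scaling, it has no $t_j>0$ equal to $T$ or $\alpha T$, and the event in Theorem \ref{thm:counter}(1) has probability at least $T^{-C}$.
\end{lemma}

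\begin{proof}[Proof of Theorem \ref{thm:counter}(1) assuming Lemma \ref{lem:step}]
Start with a metric that is flat on infinitely many disjoint balls. Apply the lemma in the $m$-th ball, with $T_m$ so large that $\psi(T_m)>C+1$. The event is $C^1$-open among functions with regular zero set, and $\Ec(T_m)$ depends continuously on the metric. So if the later $T_l$ grow fast enough, the metrics converge in $C^\infty$ and each event keeps at least half of its probability.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
By Weyl's law we may choose $T$ so that $1$, and $\alpha^2$ if $\alpha>0$, are at distance at least $T^{-n-1}$ from the spectrum of $-\Delta$ on $\M_T$. Let $\Lambda=T^{N}$ and $a=\Lambda^{-N'}$. The constant $N\ge n+1$ will depend only on $n$. Then $N'$ is chosen large in terms of $m$ and $n$, and then an integer $l$ is chosen large in terms of $NN'$.

\emph{The metric.} In flat coordinates $u$ on $\M_T$ centred in $B$, let $W=\chi(u)\cos\Lambda u_2$, where $\chi\in C_c^\infty(B(1))$ equals $1$ near $0$. Take the metric
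\[
(1+aW)^{-1}du_1^2+(1+aW)du_2^2+du_3^2+\dots+du_n^2 .
\]
Its volume form is unchanged, and its eigenvalues change by factors $1+O(a)$. Its Laplacian is $\Delta_a=\Delta+a\dot\Delta+O(a^2)$, where $\dot\Delta=\partial_1W\partial_1-\partial_2W\partial_2$. Let $\Ec_0$ and $\Ec_a$ be the old and new spaces, and $\Pi_a$ the new projection.

For an eigenfunction $\phi\in\Ec_0$ with eigenvalue $\nu$, we solve $(\Delta+\nu)S\phi=-\dot\Delta\phi$ recursively by a finite sum $S\phi=\operatorname{Re}\big(e^{i\Lambda u_2}\sum_{j\ge1}\Lambda^{-j}s_j\big)$ with compactly supported $s_j$, up to an error $O(\Lambda^{-10})$ in $C^{n+3}$. Extend $S$ linearly. Near the origin the first two terms are
\begin{equation}\label{eq:ripple}
Sf_0=\frac{\sin\Lambda u_2}\Lambda\,\partial_2f_0+\frac{\cos\Lambda u_2}{\Lambda^2}\,(\partial_1^2+\partial_2^2)f_0+O(T^n\Lambda^{-3}\|f_0\|).
\end{equation}
We have $(\Delta_a+\nu)(\phi+aS\phi)=O(a\Lambda^{-10})$ in $C^{n+3}$. By the spectral gap, the map $U=\Pi_a(1+aS):\Ec_0\to\Ec_a$ satisfies
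\begin{equation}\label{eq:U}
\|Uf_0-f_0-aSf_0\|_{C^2}\le a\Lambda^{-3}\|f_0\| .
\end{equation}
It is bijective and is an isometry up to $O(a)$. So on $\{\|f_0\|\le2\}$ it carries the Gaussian measure of $\Ec_0$ to that of $\Ec_a$ up to a factor $1+o(1)$. It therefore suffices to study $f=Uf_0$ for a Gaussian $f_0\in\Ec_0$.

\emph{The event.} Let $u'=(u_1,u_3,\dots,u_n)$. Apply Lemma \ref{lem:quasi} to polynomial multiples of a fixed Schwartz function. It shows that the $l$-jet of $f_0$ at $0$ is uniformly nondegenerate. For each $c>0$ it is also uniformly nondegenerate jointly with $\jet f_0(x)$, for $\dist(x,0)\ge c$. So with probability at least $T^{-C}$ this $l$-jet is within $a\Lambda^{-3}$ of that of $|u'|^2$. Conditionally on any such jet, the following hold together with probability at least $1/2$:
\begin{itemize}
\item $\|f_0\|\le2$ and $\|f_0\|_{C^{l+1}(B(1))}\le C$, and hence $\partial_1^2f_0\ge1$ on some ball $B(c)$;
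\item $|\jet f_0|\ge T^{-C_0}$ outside $B(c)$, where $C_0=n^2+n+1$.
\end{itemize}
The second follows from a union bound over a net of spacing $T^{-C_0-n}$.

\emph{The nodal set.} On $B(1/T)$, Taylor's formula with \eqref{eq:ripple} and \eqref{eq:U} gives
\[
f=|u'|^2+2a\Lambda^{-2}(\cos\Lambda u_2+o(1)).
\]
So $f$ has at least $c\Lambda/T$ negative domains. The maximum point of a positive domain lies outside $B(c)$, and there $f\ge T^{-C_0}/2$. The domain then contains a ball of radius $T^{-C_0-n}$. So the number $N_+$ of positive domains is $O(T^{n(C_0+n+1)})$.

The tree $X(f)$ is bipartite, and the sum of $\deg-1$ over its negative vertices is $N_+-1$. Hence all but $2N_+$ edges lead to a leaf. Taking $N=n(C_0+n+1)+3$ proves the lemma.
\end{proof}

\subsection{Analytic metrics}

\begin{proof}[Proof of Theorem \ref{thm:counter}(2)]
Here we do not rescale. Use coordinates $x\in(\R/2\pi\Z)^3$ and $y\in(\R/2\pi\Z)^{n-3}$, and write $y'=(y_3,\dots,y_{n-3})$. Take large, rapidly increasing integers $\Lambda_j$, and put
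\[
\eps_j=e^{-\Lambda_j},\qquad W_j=\sum_{i=1}^3\cos\Lambda_jx_i,\qquad\Phi=1+\sum_j\eps_jW_j,\qquad V=1+\frac{\Delta_x\Phi}\Phi .
\]
The metric $dx^2+V^{-1}dy_1^2+V\,dy_2^2+dy'^2$ is analytic. It is the product of a five-dimensional manifold $\M'$ and a flat torus, and its Laplacian is $\Delta_x+V\partial_{y_1}^2+V^{-1}\partial_{y_2}^2+\Delta_{y'}$. Thus the characters in $x$ are eigenfunctions, and so is $\Phi\cos y_1$. Consequently
\[
h=1+\sum_{i<j}\eps_iW_i+2\eps_j-\Phi\cos y_1=\Phi\cdot(1-\cos y_1)+\eps_j(2-W_j+o(1))
\]
is a sum of eigenfunctions of frequency at most $\Lambda_{j-1}$.

Define $T$ by $\Lambda_j^3=T^{n+1/2}$. We may assume that $\Lambda_{j-1}=o(T)$. With $l=\lfloor(1+\alpha)T/2\rfloor$, the function
\[
f_*=T^{-n}\Big(h+\sum_{i\ge3}(1-\cos y_i)\Big)\cos ly_3
\]
lies in $\Ec$ and has $d\|f_*\|^2\le1$.

Let $\Ec_2\subseteq\Ec$ consist of the functions vanishing to third order on $\M'\times\{0\}$, and let $\Ec_1$ be its orthogonal complement. The Taylor coefficients in $y'$ of an element of $\Ec$ are sums of eigenfunctions of $\M'$ of frequency at most $T$. Hence $\dim\Ec_1=O(T^5)$. Consider the event that $f-f_*=f_1+f_2$ with $f_i\in\Ec_i$, $\|f_1\|\le\eps_j^2$ and $\|f_2\|\le2$. It is the translate by $f_*$ of a symmetric set. By the Cameron--Martin formula its probability is at least $\exp(-C\Lambda_jT^5)$. For $n\ge8$ this is at least $\exp(-CT^{n-1/6})$.

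On this event $|f-f_*|\le T^n\eps_j^2+T^{n+3}|y'|^3$. Consider the tube $|y'|\le T^{-2n-4}$. The function $f$ is positive on its boundary. It is also positive on the walls $\cos\Lambda_jx_i=-1$ inside the tube, where $W_j\le1$. It is negative at the points with $y=0$ and $W_j=3$. The walls cut the tube into $\Lambda_j^3$ cells, and each cell contains such a point. So $f$ has at least $T^{n+1/2}$ nodal domains, and therefore at least $T^{n+1/3}$ nodal components.
\end{proof}

\end{document}
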